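\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Cst}{\mathrm{C}^*}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Isotropy algebras and nuclear dimension]{Isotropy algebras and the nuclear dimension of twisted groupoid $\Cst$-algebras}
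\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a twist $E$ over an amenable \'etale groupoid $G$ with finite-dimensional unit space, and prove that $\Cst(E;G)$ inherits regularity from the isotropy groups of $G$. Suppose that the twisted $\Cst$-algebra of each isotropy group has finite nuclear dimension. If $\Cst(E;G)$ is simple and non-elementary, then it is classifiable. If no orbit is locally closed and all ideals come from the unit space, then $\Cst(E;G)$ is $\Zz$-stable and has nuclear dimension at most one. The dynamic asymptotic dimension of $G$ plays no role. The isotropy groups may be infinite and non-abelian, may vary discontinuously, and may be non-trivial on a set of positive measure. Our proof uses a halving theorem and a matching theorem for amenable groupoids with arbitrary isotropy.
\end{abstract}

\maketitle

\section{Introduction}

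A simple, separable, non-elementary $\Cst$-algebra is called \emph{classifiable} if it satisfies the universal coefficient theorem (UCT) and has finite nuclear dimension \cite{WZ}. Every classifiable $\Cst$-algebra comes from a twist $E$ over an \'etale groupoid $G$ \cite{Li}. Conversely, the reduced algebra of a twist is nuclear exactly when $G$ is amenable \cite{Tak}, and it then satisfies the UCT \cite{BaLi}. To recognize classifiability from the groupoid, one therefore has to recognize finite nuclear dimension.

There have been two main approaches. The first bounds the nuclear dimension by a dimension of the dynamics. Guentner, Willett and Yu did this for principal groupoids using dynamic asymptotic dimension \cite{GWY}. Courtney, Duwenig, Georgescu, an Huef and Viola extended their bound to twists \cite{CDGHV}, and B\"onicke and Li removed principality \cite{BoLi}. Finite dynamic asymptotic dimension forces the isotropy groups to be locally finite. Larger isotropy groups have been treated when they vary continuously \cite{CDGHV,aHW}, and for group actions that admit long thin covers \cite{HW}.

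The second approach goes through castles and dynamical comparison \cite{KS}. Glasner and Liu recently proved comparison for all zero-dimensional actions of amenable groups, which settles the case of free minimal actions of these groups on finite-dimensional spaces \cite{GL}. Liu, Ma and Wu have comparison theorems for minimal ample groupoids \cite{LMW}. The castles of \cite{KS} require the isotropy to be negligible for every invariant measure, and this can fail even for minimal, topologically free actions of amenable groups \cite{Jos}.

We show that neither a dynamical dimension nor negligible isotropy is needed. It suffices to look at the isotropy groups one at a time.

\begin{thmintro}
Let $E$ be a twist over a second-countable, locally compact, Hausdorff, amenable and \'etale groupoid $G$ whose unit space $X$ has finite covering dimension. Suppose that the twisted $\Cst$-algebra of every isotropy group has finite nuclear dimension.
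\begin{enumerate}
\item If $\Cst(E;G)$ is simple and non-elementary, then it is classifiable.
\item Every simple quotient of $\Cst(E;G)$ has nuclear dimension at most one.
\item If no orbit is locally closed and every ideal of $\Cst(E;G)$ is generated by its intersection with $C_0(X)$, then $\Cst(E;G)$ absorbs the Jiang--Su algebra $\Zz$ and has nuclear dimension at most one.
\end{enumerate}
\end{thmintro}

The hypothesis holds for every twist if each isotropy group is locally finite or virtually polycyclic \cite{EW}. No uniform bound is required, and the isotropy groups at different points need not be related in any way. Our main result, Theorem~\ref{main}, is more general still. It needs the hypothesis only on a dense set of full measure, in a suitable sense. It accepts finite radius of comparison in place of finite nuclear dimension, and it allows noncommutative coefficients.

The assumption on $\dim X$ cannot be dropped \cite{GK}. The assumption on orbits in (3) is necessary for $\Zz$-stability when $G$ is strongly effective (Corollary~\ref{cor-effective}). We do not bound the nuclear dimension of non-simple algebras with locally closed orbits, or with ideals that $X$ does not detect. There the results of \cite{CDGHV,BoLi,aHW,HW} are not superseded.

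The difficulty in the proof is that the isotropy need not be open. Near a point fixed by a bisection, that bisection may move points slightly along very long orbits, so a tower over the point does not extend to a tower over a neighborhood. It extends only after multiplication by a slowly varying cut-off. For a single invariant measure we can make the transition region of the cut-off negligible, but other invariant measures may be concentrated on it.

We overcome this with a halving theorem, Theorem~\ref{dynamics}(1), which splits $X$ into two almost invariant halves for all invariant measures at once. We build the halves by small moves whose first-order effect vanishes and whose second-order effect is favorable. Such a move remains favorable after multiplication by a cut-off, so the transition regions do no harm. Halving lets us average solutions to a comparison problem, and so reduces that problem to one measure at a time, where the isotropy algebras solve it. A matching theorem, Theorem~\ref{dynamics}(2), then removes the remaining error.

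Several ideas have predecessors. For free actions, halving is a form of uniform property~$\Gamma$ \cite{KS,KLTV}, and we use it as complemented partitions of unity are used in \cite{CETWW}. The moves resemble the partial colorings of \cite{LM}, and slowly varying cut-offs near fixed points appear in \cite{HW}. The matching theorem is a weak form of dynamical comparison and overlaps with \cite{GL,LMW} in dimension zero; its cancellation of cycles is a standard rounding device (compare \cite{BF}). The last step, from the Cuntz semigroup to $\Zz$-stability and nuclear dimension, uses the recent preprints \cite{OA1,OA2}.

\subsubsection*{Structure of the paper}
Section~\ref{sec-prelim} introduces isotropy algebras and collects the results that we quote. In Section~\ref{sec-dyn} we prove the halving and matching theorems. We prove the main theorem in Section~\ref{sec-main}, and apply it to twists, Cartan subalgebras and crossed products in Section~\ref{sec-app}.

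\section{Preliminaries}\label{sec-prelim}

\subsection{Groupoids}
Throughout, $G$ is a second-countable, locally compact, Hausdorff and \'etale groupoid with unit space $X$ and range and source maps $r,s$. An open bisection $S$ induces a homeomorphism $s(S)\to r(S)$. We fix a countable basis of open bisections which contains $X$ and is closed under products and inverses, and write $\Tt$ for the set of induced partial homeomorphisms. We also fix a countable family $\Kk$ of compact subsets of $X$ which contains a neighborhood basis of every compact set.

For $K\subset G$ and $Y\subset X$ put $K\cdot Y=Y\cup r(KY)$, and write $K^l\cdot Y$ for the $l$-fold iterate. If $K$ is compact, this operation preserves compact sets and finite sets. A Borel measure on $X$, possibly infinite, is \emph{invariant} if it is preserved by every $\theta\in\Tt$. The invariant measures of mass at most $1$ form a weak$^*$ compact convex set $M(G)$.

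We call $G$ \emph{recurrent} if no orbit is locally closed. By Baire's theorem, this means that an orbit which meets an open set meets it infinitely often. Recurrence passes to the restriction $G|_O$ to an open set $O$. We use two standard facts.
\begin{enumerate}
\item[(G1)] If $G$ is amenable and $\mu$ is a finite Borel measure on $X$, then on an invariant conull Borel set the orbit relation is an increasing union of Borel equivalence relations with finite classes \cite{ADR,CFW}. (Dominate $\mu$ by a quasi-invariant measure.) Amenability passes to transformation groupoids $G\ltimes\widetilde X$ \cite{ADR}.
\item[(G2)] If all orbits are infinite, then a Borel set which meets each orbit in a finite set is null for every $\nu\in M(G)$.
\end{enumerate}
We call a set \emph{thin} if it meets each orbit in a finite set.

\subsection{Isotropy algebras}
Let $A$ be a separable $\Cst$-algebra with a nondegenerate homomorphism $C_0(X)\to A$. We suppress this homomorphism, which need not be injective. An element $a\in A$ is \emph{homogeneous of type} $\theta\in\Tt$ if $a=ae$ for some $e\in C_c(\dom\theta)$, and $fa=a\,(e\cdot(f\circ\theta))$ for all $f\in C_0(X)$. The homogeneous elements span a $*$-algebra $\Aa$.

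\begin{defn}
We say that $A$ is \emph{fibered over $G$} if $\Aa$ is dense and the following holds. For every $\theta\in\Tt$ and $x\in\dom\theta$ there are $v$ of type $\theta$ and $e\in C_c(\dom\theta,[0,1])$, equal to $1$ near $x$, such that $v^*v=e$ and $vv^*=e\circ\theta^{-1}$. We then say that $v$ \emph{implements} $\theta$ on $\{e=1\}$.
\end{defn}

For a Borel set $Y\subset X$, let $p_Y\in A^{**}$ be the image of its characteristic function. If $a$ has type $\theta$, then $p_Ya=ap_{\theta^{-1}(Y)}$. Hence every $a\in\Aa$ is \emph{controlled} by some compact symmetric set $K\subset G$, in the sense that $ap_Y=p_{K\cdot Y}\,ap_Y$ for all $Y$. For compact $Y$ define the unital $\Cst$-algebra
\[
A_Y=\{ap_Y : a\in A,\ ap_Y=p_Ya\}\subset A^{**}.
\]
A homogeneous element $a$ either commutes with $p_x$ or satisfies $p_xap_x=0$. Thus $A_x=p_xAp_x$. We call this the \emph{isotropy algebra} at $x$ (compare \cite{EP}). Up to isomorphism it is constant along orbits.

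\begin{example}\label{ex-twist}
Let $E$ be a twist over $G$, as in \cite[Section~2]{CDGHV}, and let $A$ be a quotient of $\Cst(E;G)$. Functions in $C_c(E;G)$ supported over basic bisections are homogeneous, and twists are locally trivial, so $A$ is fibered over $G$. Let $\epsilon\in E$ have range and source $x$, and let $v$ be supported over a bisection with $v(\epsilon)=1$. The unitary $vp_x\in A_x$ depends only on $\epsilon$. These unitaries generate $A_x$ and satisfy the relations of the twisted group $\Cst$-algebra $\Cst(E|_x;G|_x)$ of the isotropy group. So $A_x$ is a quotient of that algebra.
\end{example}

If $O\subset X$ is open, then $A|_O=\overline{C_0(O)AC_0(O)}$ is fibered over $G|_O$, with the same isotropy algebras. If $O$ is invariant, then $A|_O$ is the ideal generated by $C_0(O)$, and we call such ideals \emph{dynamical}. The stabilization of $A$ is fibered over $G\times(\NN\times\NN)$, again with the same isotropy algebras.

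\subsection{The Cuntz semigroup and nuclear dimension}
We write $\precsim$ for Cuntz subequivalence, $\Cu(A)$ for the Cuntz semigroup and $\ll$ for compact containment; see \cite{APT}. For $x\in\Cu(A)$, let $\widehat x$ be the function $\lambda\mapsto\lambda(x)$ on the functionals $\lambda\colon\Cu(A)\to[0,\infty]$. We use the following facts.
\begin{enumerate}
\item[(C1)] If $c\le c'$ are self-adjoint, then $c_+\precsim c'_+$. Also $(\xi^*c\xi)_+\precsim c_+$, and $(\xi^*\xi-\eps)_+$ is equivalent to $(\xi\xi^*-\eps)_+$.
\item[(C2)] If $x+z\le y$, $x'\ll x$ and $z'\ll z$, then there is $c$ with $x'+c\le y\le x+c$ and $z'\le c$. This is axiom (O5) of \cite{APT}.
\item[(C3)] If $\widehat x\le\alpha\widehat y$ with $\alpha<1$, and $x'\ll x$, then $(k+1)x'\le ky$ for some $k$ \cite{Rob2}. If $\Cu(A)$ is \emph{almost unperforated}, meaning that $(k+1)x\le ky$ always implies $x\le y$, it follows that $x\le y$.
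\item[(C4)] If $A$ is exact, then every functional is the dimension function $d_\tau$ of a lower semicontinuous trace $\tau$ \cite{ERS}.
\item[(C5)] If $A$ has nuclear dimension at most $d$ and $(k_j+1)x\le k_jy_j$ for $0\le j\le d$, then $x\le y_0+\dots+y_d$ \cite{Rob1}.
\end{enumerate}

For open $U\subset X$, let $[U]\in\Cu(A)$ be the class of any $f\in C_0(X)_+$ with $\{f>0\}=U$. Then $[U]=[\theta U]$ if $\theta$ is implemented on $U$. Also $[U]+[V]=[U\cup V]+[U\cap V]$, because $f\oplus g$ and $\max(f,g)\oplus\min(f,g)$ are approximately unitarily equivalent. Hence
\begin{equation}\label{eq-mult}
\textstyle\sum_i 1_{U_i}\le n1_V\quad\Longrightarrow\quad \sum_i[U_i]\le n[V].
\end{equation}

\begin{defn}\label{def-tame}
Let $m\ge2$. A unital $\Cst$-algebra $B$ is \emph{$m$-tame} if $x\le y_1+\dots+y_m$ whenever $x,y_j\in\Cu(B)$ satisfy $\widehat x+m\widehat{[1]}\le\widehat y_j$ for every $j$. It is \emph{tame} if it is $m$-tame for some $m$.

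An algebra $A$ fibered over $G$ has \emph{tame isotropy} if the set of $x$ for which $A_x$ is tame
\begin{enumerate}
\item meets every non-empty, locally closed, invariant subset of $X$, and
\item is conull in $O$ for every open $O\subset X$ and every $\nu\in M(G|_O)$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem-tame}
If a unital $\Cst$-algebra has finite nuclear dimension or finite radius of comparison, then all its quotients are tame.
\end{lemma}

\begin{proof}
Both properties pass to quotients \cite{WZ,BRTTW}. Finite radius of comparison says that, for some $m$, the inequality $\widehat x+m\widehat{[1]}\le\widehat y$ implies $x\le y$. Now suppose that the nuclear dimension is less than $m$, and let $x,y_j$ be as in the definition. If $x'\ll x''\ll x$, then $x''\le k[1]$ for some $k$, and so $(1+1/k)\widehat{x''}\le\widehat y_j$. By (C3) and (C5), $x'\le\sum_jy_j$.
\end{proof}

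We call $\Cu(A)$ \emph{fully almost divisible} if for all $x\in\Cu(A)$ and $n\ge1$ there is $y$ with $ny\le x\le(n+1)y$.

\begin{thm}[\cite{OA1,OA2}]\label{thm-quoted}
Let $A$ be separable and nuclear. If $\Cu(A)$ is almost unperforated and fully almost divisible, then $A$ is $\Zz$-stable. If $A$ is $\Zz$-stable, then it has nuclear dimension at most one.
\end{thm}

For simple $A$ one may instead use \cite{EHSSTW} together with \cite{CETWW,CE}.

\section{Halving and matching}\label{sec-dyn}

The following theorem summarizes this section. It makes no assumption on the isotropy.

\begin{thm}\label{dynamics}
Suppose that $G$ is amenable and that $\dim X=N<\infty$.
\begin{enumerate}
\item If $G$ is recurrent, then there are $\psi_k\in C_c(X,[-1,1])$ such that $\psi_k\circ r-\psi_k\circ s\to0$ uniformly on compact subsets of $G$, and
\[
\nu\bigl(f\cdot(g\circ\psi_k)\bigr)\longrightarrow\tfrac12\bigl(g(1)+g(-1)\bigr)\,\nu(f)
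\]
uniformly in $\nu\in M(G)$, for all $f\in C_0(X)$ and $g\in C[-1,1]$.
\item Let $C\subset X$ be compact and $V\subset X$ open, and suppose that $3\nu(C)\le\nu(V)$ for every invariant Borel measure $\nu$. Then there are finitely many open bisections $S_i$ such that $C\subset\bigcup_is(S_i)$ and $\sum_i1_{r(S_i)}\le(2N+2)1_V$. They can be chosen subordinate to any given open cover of $G$.
\end{enumerate}
\end{thm}

\subsection{Boundaries and cut-offs}
The first lemma is a general position argument in the spirit of \cite{Lin}. For the dimension theory, see \cite[Chapter~1]{Eng}.

\begin{lemma}\label{lem-thin}
Suppose that $\dim X=N<\infty$.
\begin{enumerate}
\item $X$ has a basis of precompact open sets with thin boundaries.
\item $X$ is a union of invariant sets $X_0,\dots,X_N$ such that, for each $j$, there is a basis of $X$ whose boundaries miss $X_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
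For (1), let $Z\in\Kk$, and let $g_0,\dots,g_N\in\Tt$ be defined on $Z$ with the sets $g_kZ$ disjoint. Consider those $f\in C_0(X,\RR)$ for which $(f\circ g_k)_k\colon Z\to\RR^{N+1}$ omits $(1,\dots,1)$. They form an open set, which is dense because $\dim Z\le N$. If $f$ lies in all of these countably many sets, then $f^{-1}(1)$ meets each orbit in at most $N$ points. By Baire's theorem such $f$ are dense, so the sets $\{f>1\}$ form a basis.

For (2), let $Y$ be an invariant set of dimension at most $k$. Take a countable basis of $Y$ whose boundaries in $Y$ have dimension at most $k-1$, and let $Y'$ be the saturation of the union of these boundaries. Then $\dim Y'\le k-1$ by the countable sum theorem, and $\dim(Y\setminus Y')\le0$. So $X$ is a union of $N+1$ invariant sets of dimension at most zero. The separation theorem for zero-dimensional subspaces gives the bases.
\end{proof}

\begin{lemma}\label{lem-cutoff}
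Let $Z\subset X$ be compact, let $U\supset Z$ be open and let $\eta>0$. Suppose we are given finitely many $h\in\Tt$ which fix $Z$ pointwise, and finitely many continuous functions $t$ on $U$. Then there is $\chi\in C_c(U,[0,1])$, equal to $1$ on $Z$, such that for all these $h$ and $t$,
\[
\supp\chi\subset\dom h\cap\ran h\qquad\text{and}\qquad|(\chi t)\circ h-\chi t|<\eta\ \text{ on }\dom h.
\]
If $X$ is zero-dimensional, then $\chi$ can be chosen locally constant.
\end{lemma}

\begin{proof}
Shrink $U$ so that it lies in each $\dom h\cap\ran h$, each $t$ is bounded on $U$, and $|t\circ h-t|<\eta/2$ on $U\cap h^{-1}U$. Choose $\chi_1,\chi_2,\ldots\in C_c(U,[0,1])$, each equal to $1$ near $Z$, such that $\chi_k=1$ on all the sets $h^{\pm1}(\supp\chi_{k+1})$. This is possible because each $h$ fixes $Z$. Then $\chi=\frac1n\sum_{k\le n}\chi_k$ satisfies $|\chi\circ h-\chi|\le1/n$, and works for large $n$.
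\end{proof}

\subsection{Halving}
In this subsection $G$ is amenable and recurrent, and $\dim X<\infty$. The next lemma supplies the moves described in the introduction. Each move is harmless for every measure and useful for some.

\begin{lemma}\label{lem-moves}
Fix $\theta_1,\dots,\theta_d\in\Tt$, functions $w_i\in C_c(\dom\theta_i)_+$, an integer $p\ge1$ and $\delta>0$. Put
\[
Q_\nu(q,u)=\nu(qu^2)-\sum_{i=1}^d\nu\bigl(w_i\,(u-u\circ\theta_i)^2\bigr).
\]
Then $M(G)$ is a union of countably many sets $M_k$ with the following property. Given $k$, a continuous $q\colon X\to[-1,1]$, functions $\ell_1,\dots,\ell_p\in C_c(X,\RR)$ and $\eta>0$, there is $u\in C_c(X,[-1,1])$ such that
\begin{enumerate}
\item $|\nu(\ell_ju)|\le\eta$ for all $j$, and $Q_\nu(q,u)\ge-\eta$, for every $\nu\in M(G)$;
\item $Q_\nu(q,u)\ge\nu(q)-\delta-\eta$ for every $\nu\in M_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
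A \emph{tower} consists of a set $B\in\Kk$, maps $g_1,\dots,g_n\in\Tt$ defined on $B$, a partition of $\{1,\dots,n\}$ into \emph{blocks}, and a set of triples $(i,k,l)$ called \emph{links}. In a link, $k$ and $l$ lie in the same block and $g_kB\subset\dom\theta_i$. The \emph{base} of the tower is the compact set
\[
Z=\{z\in B:\theta_ig_kz=g_lz\text{ for every link }(i,k,l)\},
\]
which we require to be non-empty. A \emph{castle} is a finite family of towers in which all the sets $g_kB$ are disjoint. There are countably many castles.

For a block $\beta$ and a function $f$ on $X$, put $f^\beta=\sum_{k\in\beta}f\circ g_k$. Also put
\[
b_\beta=\sum w_i\circ g_k+\sum(w_i\circ\theta_i^{-1})\circ g_l .
\]
The first sum runs over $i\le d$ and $k\in\beta$ for which there is no link $(i,k,\cdot)$, and the second over $i\le d$ and $l\in\beta$ for which there is no link $(i,\cdot,l)$. Let $n_0$ be the largest size of a block in the castle, and let $Y$ be the union of the sets $g_kZ$. The castle \emph{fits} $\nu$ if
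\begin{equation}\label{eq-fit}
\nu(X\setminus Y)+\sum_{\text{towers}}\int_Z\Bigl(pn_0+2\sum_\beta b_\beta\Bigr)\,d\nu<\delta .
\end{equation}
Let $M_k$ be the set of measures that the $k$th castle fits.

We show that these sets cover $M(G)$. Given $\nu$, use (G1) to choose Borel subrelations $\Rr_1\subset\Rr_2$ of the orbit relation with finite classes, as follows. The classes of $\Rr_1$ have at most $n_0$ points, for some $n_0$, and
\[
\sum_i\int_{\{x\,:\,(x,\theta_ix)\notin\Rr_1\}}w_i\,d\nu<\delta/8.
\]
The relation $\Rr_2$ has a Borel transversal of measure less than $\delta/(4pn_0)$, which is possible since orbits are infinite. Split the transversal into countably many Borel sets, on each of which the $\Rr_2$-classes are enumerated by fixed maps $g_k\in\Tt$ and have a fixed pattern of blocks and links. Here the blocks are the $\Rr_1$-classes, and the links record all equalities $\theta_ig_kz=g_lz$ within blocks. For these Borel bases the left side of \eqref{eq-fit} is less than $3\delta/4$. Replace them by finitely many compact subsets $Z_0$ with small loss, and choose small neighborhoods $B\in\Kk$ of the sets $Z_0$. Since $Z_0\subset Z\subset B$, the resulting castle fits $\nu$.

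Now fix a castle, $q$, the $\ell_j$, and a small $\eta'>0$. Below, $O(\eta')$ denotes a quantity bounded by $\eta'$ times a constant that depends on neither $\eta'$ nor $\nu$. Work in one tower and put $q_\beta=q^\beta-2b_\beta$, so that $q_\beta\le n_0$. For $z\in Z$ consider the polytope of vectors $(\sigma_\beta)$ with entries in $[-1,1]$ such that
\[
\sigma_\beta=0\ \text{ if }q_\beta(z)<0,\qquad \sum_\beta\sigma_\beta\ell_j^\beta(z)=0\ \text{ for }1\le j\le p.
\]
At an extreme point, $|\sigma_\beta|=1$ for all but at most $p$ of the blocks with $q_\beta(z)\ge0$. So on a neighborhood of $z$ this vector satisfies
\begin{equation}\label{eq-sigma}
\Bigl|\sum_\beta\sigma_\beta\ell_j^\beta\Bigr|<\eta',\qquad
\sum_\beta q_\beta\sigma_\beta^2>\Bigl(\sum_\beta q_\beta-pn_0\Bigr)_+-\eta'.
\end{equation}
Cover $Z$ by finitely many such neighborhoods $U_1,U_2,\dots$ with compact thin boundaries. By (G2) and Dini's theorem there is a continuous $\zeta\colon X\to[0,1]$ which vanishes on these boundaries and has $\nu(\{\zeta<1\})<\eta'$ for all $\nu\in M(G)$. On $U_a\setminus\bigcup_{a'<a}\overline{U_{a'}}$, let $(t_\beta)$ be $\zeta$ times the vector chosen for $U_a$, and let it be zero elsewhere. The functions $t_\beta$ are continuous.

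For each link, $g_l^{-1}\theta_ig_k$ fixes $Z$ pointwise. Apply Lemma~\ref{lem-cutoff} to these maps, the $t_\beta$ and $\eta'$. We obtain $\chi$, supported in $\bigcup_aU_a$ and so close to $Z$ that all the sets $g_k(\supp\chi)$ in the castle are disjoint. Put $u_k=(\chi t_\beta)\circ g_k^{-1}$ for $k\in\beta$, and let $u$ be the sum of the $u_k$ over all towers. By invariance of $\nu$ and \eqref{eq-sigma}, $\nu(\ell_ju)=O(\eta')$.

For a link $(i,k,l)$ we have $|u_k-u_l\circ\theta_i|<\eta'$. Hence
\[
(u-u\circ\theta_i)^2\le2\sum u_k^2+2\sum(u_l\circ\theta_i)^2+O(\eta'),
\]
where the sums run over the unlinked indices, as in the definition of $b_\beta$. Integrating and using \eqref{eq-sigma} gives
\begin{align*}
Q_\nu(q,u)&\ge\sum_{\text{towers}}\int\chi^2\sum_\beta q_\beta t_\beta^2\,d\nu-O(\eta')\\
&\ge\sum_{\text{towers}}\int_Z\Bigl(\sum_\beta q_\beta-pn_0\Bigr)_+d\nu-O(\eta').
\end{align*}
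The last sum is non-negative. If the castle fits $\nu$, it is at least $\nu(q)-\delta$ by \eqref{eq-fit}. Take $\eta'$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dynamics}(1)]
\emph{Step 1: invariance in measure.} Let $f_1,\dots,f_p\in C_c(X,\RR)$ and $\theta_1,\dots,\theta_d\in\Tt$. Let $w_0\in C_c(X,[0,1])$, $w_i\in C_c(\dom\theta_i,[0,1])$ and $0<\eps<1$. We find $\psi\in C_c(X,[-1,1])$ such that, for all $\nu\in M(G)$,
\begin{equation}\label{eq-step1}
|\nu(f_j\psi)|<\eps\quad\text{and}\quad\nu(e)<4\eps,\quad\text{where }e=w_0(1-\psi^2)+\sum_iw_i|\psi-\psi\circ\theta_i|.
\end{equation}

Choose $\delta>0$ with $17d\delta<\eps^3$. Put $\rho(t)=(t^2+\delta^2)^{1/2}$ and
\[
P_\nu(\psi)=\nu\bigl(w_0(1-\psi^2)\bigr),\qquad
D_\nu(\psi)=\sum_i\nu\bigl(w_i\,\rho(\psi-\psi\circ\theta_i)\bigr).
\]
Let $v\in C_c(X,\RR)$ with $|v|\le1/8$. Then $\psi'=\psi+v(1-\psi^2)$ again takes values in $[-1,1]$, and
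\begin{equation}\label{eq-P}
P_\nu(\psi')=P_\nu(\psi)+\nu(\ell v)-\nu\bigl(w_0(1-\psi^2)^2v^2\bigr),\qquad \ell=-2w_0\psi(1-\psi^2).
\end{equation}
To estimate $D_\nu(\psi')$, let $y=\theta_ix$ and $t=\psi(x)-\psi(y)$. Then $\psi'(x)-\psi'(y)=t+t_1+t_2$, where
\[
t_1=-v(x)\bigl(\psi(x)+\psi(y)\bigr)t,\qquad t_2=\bigl(v(x)-v(y)\bigr)\bigl(1-\psi(y)^2\bigr).
\]
We have $|2t_1|\le4|v(x)||t|\le|t|/2$, and $0\le\rho''(a)\le\min(1/\delta,\delta/a^2)$. Convexity and Taylor's theorem give
\begin{align*}
\rho(t+t_1+t_2)&\le\tfrac12\rho(t+2t_1)+\tfrac12\rho(t+2t_2)\\
&\le\rho(t)+\rho'(t)(t_1+t_2)+16\delta v(x)^2+t_2^2/\delta .
\end{align*}
Put $\kappa_i=w_i\,\rho'(\psi-\psi\circ\theta_i)$ and $\ell'=(1-\psi^2)\sum_i(\kappa_i-\kappa_i\circ\theta_i^{-1})$. By invariance of $\nu$,
\begin{equation}\label{eq-D}
D_\nu(\psi')\le D_\nu(\psi)+\nu(\ell'v)+16d\delta\,\nu(v^2)+\frac1\delta\sum_i\nu\bigl(w_i(v-v\circ\theta_i)^2\bigr).
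\end{equation}

Apply Lemma~\ref{lem-moves} with the weights $w_i/\delta$ and the integer $p+2$. Choose a sequence $(k_n)$ in which every index occurs infinitely often, and $\eta_n>0$ with $\sum\eta_n<\eps/3$. Let $\psi_0=0$. Given $\psi_n$, let $u_n$ be provided by the lemma for $k_n$, $\eta_n$, the function
\[
q_n=\eps w_0(1-\psi_n^2)^2-16d\delta,
\]
and the functions $\ell$, $\ell'$ and $f_j(1-\psi_n^2)$ belonging to $\psi_n$. Put $\psi_{n+1}=\psi_n+\frac18u_n(1-\psi_n^2)$.

Then $|\nu(f_j\psi_n)|<\eps$ for all $n$. With $H_\nu=D_\nu+\eps P_\nu$, equations \eqref{eq-P} and \eqref{eq-D} give
\[
P_\nu(\psi_{n+1})\le P_\nu(\psi_n)+\eta_n,\qquad
H_\nu(\psi_{n+1})\le H_\nu(\psi_n)+\eta_n-\tfrac1{64}Q_\nu(q_n,u_n).
\]
Since $Q_\nu(q_n,u_n)\ge-\eta_n$, we get $H_\nu(\psi_n)<3\eps$ for all $n$. Since also $H_\nu\ge0$, we get $Q_\nu(q_n,u_n)\to0$. Each $\nu$ lies in $M_{k_n}$ for infinitely many $n$, so $\liminf_n\nu(q_n)\le\delta$. By the Cauchy--Schwarz inequality,
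\[
\liminf_nP_\nu(\psi_n)^2\le17d\delta/\eps<\eps^2.
\]
Thus the continuous functions $\nu\mapsto P_\nu(\psi_n)+\sum_{l\ge n}\eta_l$ decrease pointwise to a limit below $\eps$. By compactness of $M(G)$, one of them is below $\eps$ everywhere. The corresponding $\psi_n$ satisfies \eqref{eq-step1}.

\emph{Step 2: invariance in norm.} Let $C\subset X$ be a compact set containing the supports of the $f_j$, let $K\subset G$ be compact and symmetric, and let $l\ge1$. Take $w_0=1$ on $C$. Choose the $\theta_i$ and $w_i$ so that, for $x\in C$, every point of $K^l\cdot x$ equals $\theta_ix$ for some $i$ with $w_i(x)=1$. Let $\psi$ and $e$ be as in \eqref{eq-step1}, and put
\[
Y_\pm=\{x\in C:e(x)\le\tfrac14,\ \pm\psi(x)\ge0\}.
\]
Then $K^l\cdot Y_\pm\subset\{\pm\psi>0\}$. By compactness we can choose $\chi^\pm_1,\dots,\chi_l^\pm\in C_c(\{\pm\psi>0\},[0,1])$ with $\chi_1^\pm=1$ on $Y_\pm$ and $\chi^\pm_{k+1}=1$ on $K\cdot\supp\chi_k^\pm$. The function $\widetilde\psi=\frac1l\sum_k(\chi_k^+-\chi_k^-)$ equals $\pm1$ on $Y_\pm$ and satisfies $|\widetilde\psi\circ r-\widetilde\psi\circ s|\le2/l$ on $K$. Moreover
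\[
\nu\bigl(C\setminus(Y_+\cup Y_-)\bigr)\le16\eps\qquad\text{and}\qquad\int_C|\widetilde\psi-\psi|\,d\nu\le36\eps.
\]
Where $\widetilde\psi=\pm1$ we have $g\circ\widetilde\psi=\frac12(g(1)+g(-1))+\frac12(g(1)-g(-1))\widetilde\psi$. We obtain the required sequence by letting $K$ exhaust $G$, the $f_j$ exhaust a dense subset of $C_0(X,\RR)$, $l\to\infty$ and $\eps\to0$.
\end{proof}

\subsection{Matching}
If $\pi$ is a local homeomorphism and $f$ has compact support, we write $\pi_*f(x)=\sum_{\pi(e)=x}f(e)$. For a measure $\mu$ we write $\pi^*\mu(f)=\mu(\pi_*f)$.

\begin{lemma}\label{lem-round}
Suppose that $G$ is amenable and $X$ is zero-dimensional. Let $\Ee$ be the abstract disjoint union of finitely many compact open bisections, each contained in a basic one, and put $C=s(\Ee)$ and $V=r(\Ee)$. Suppose that a locally constant $f\colon\Ee\to[0,\infty)$ satisfies $s_*f>2$ on $C$ and $r_*f<1$ on $V$. Then there is a clopen set $\Ee'\subset\Ee$ such that $s(\Ee')=C$ and $r$ is at most two-to-one on $\Ee'$.
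\end{lemma}

\begin{proof}
Regard $\Ee$ as the edge set of a bipartite multigraph on $C\sqcup V$, and call any function like $f$ a \emph{flow}.

We first shrink the support of the flow until it has no short cycles. Suppose that the support has no cycle of length less than $2l$. Then every closed walk of length $2l$ without backtracking in the support is a cycle. Fix one of the finitely many sequences of bisections that such a walk can follow. The starting points in $C$ of the cycles following this sequence form a compact set $Z$. For $x$ near $Z$, let $e_1(x),\dots,e_{2l}(x)$ be the edges of the corresponding walk and $h(x)$ its endpoint, so that $h$ fixes $Z$. Cut $Z$ into finitely many compact pieces and treat them in turn. We may then assume that $Z$ has a compact open neighborhood $U$ for which the sets $e_k(U)$ are disjoint.

For $x\in U$ let $t(x)=\min_{k\text{ even}}f(e_k(x))$ if all $f(e_k(x))$ are positive, and $t(x)=0$ otherwise. Apply Lemma~\ref{lem-cutoff} to $h$ and $t$ to get a locally constant $\chi$. Add $\chi(x)t(x)$ to $f(e_k(x))$ for odd $k$, and subtract it for even $k$. The new function is non-negative, its support has not grown, and it vanishes on an edge of each of these cycles starting in $Z$. The function $r_*f$ is unchanged, and $s_*f$ changes by $\chi t-(\chi t)\circ h^{-1}$, which is as small as we like. So we still have a flow.

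Repeating this, we obtain flows with decreasing clopen supports $\Ee_l$ such that $\Ee_l$ has no cycle of length at most $2l$. Thus $\Ee_\infty=\bigcap_l\Ee_l$ is a forest.

We claim that for some $l$ there is a continuous $w\colon\Ee_l\to[0,1]$ with $s_*w<3/2$ and $r_*(1-w)<3/2$. Suppose not. The Hahn--Banach theorem gives measures $\mu_l$ on $C$ and $\mu'_l$ on $V$, of total mass $1$, with
\[
\mu_l(s_*w)+\mu_l'(r_*(1-w))\ge3/2\quad\text{for all }w.
\]
In other words, $s^*\mu_l\wedge r^*\mu_l'$ has mass at least $3/2$ on $\Ee_l$. Taking weak$^*$ limits gives $\mu,\mu'$ of total mass $1$ and a measure $\kappa$ on $\Ee_\infty$, of mass at least $3/2$, with $\kappa\le s^*\mu$ and $\kappa\le r^*\mu'$.

Let $\Rr$ be a Borel equivalence relation on $X$ with finite classes. The edges $e\in\Ee_\infty$ with $(s(e),r(e))\in\Rr$ form finite trees. Root these trees in a Borel way, and send each edge to its endpoint farther from the root. This map is injective, so these edges have $\kappa$-measure at most $\mu(C)+\mu'(V)=1$. By (G1), $\kappa$ has mass at most $1$. This contradiction proves the claim.

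We may take $w$ locally constant. Let $\Ee'=\{w<1/2\}\subset\Ee_l$. A point of $V$ lies on at most two edges of $\Ee'$. A point of $C$ lies on at least three edges of $\Ee_l$, because $\Ee_l$ supports a flow, and at most two of them are outside $\Ee'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dynamics}(2)]
We first find $f\in C_c(r^{-1}(V))_+$ with $r_*f<1$, and with $s_*f>2$ on $C$. If there is none, the Hahn--Banach theorem gives a probability measure $\mu$ on $C$ such that $\mu(s_*f)\le2$ whenever $r_*f<1$. The least upper bound $\nu$ of the measures $\theta_*\mu$, for $\theta\in\Tt$, is invariant and has $\nu(C)\ge1$. Now $\nu(V)$ is the supremum of the sums $\sum_i\mu(\theta_i^{-1}V_i)$ over finite families of disjoint compact sets $V_i\subset V\cap\ran\theta_i$. Testing against disjointly supported bump functions around the $V_i$ shows that each such sum is at most $2$. This contradicts $3\nu(C)\le\nu(V)$.

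Write $f=\sum_if_i$, with $f_i\ge0$ compactly supported in a basic bisection $T_i$ subordinate to the given cover. Fix $j\le N$ and let $X_j$ be as in Lemma~\ref{lem-thin}(2). Choose a countable ring of precompact subsets of $X$ whose boundaries miss $X_j$. We can arrange that it contains a basis, and that it contains $\theta(Y)$ whenever it contains $Y$ and $\overline Y\subset\dom\theta$. The characteristic functions of these sets generate a $\Cst$-algebra $C_0(\widetilde X)\supset C_0(X)$ of bounded functions on $X$. The space $\widetilde X$ is zero-dimensional and second-countable, $G$ acts on it, and the anchor map $\pi\colon\widetilde X\to X$ is a proper surjection. The fibers over $X_j$ are single points, because the generators are continuous there.

Pull the $f_i$ back to $G\ltimes\widetilde X$, approximate them by locally constant functions, and restrict their sources to a small compact open neighborhood of $\pi^{-1}(C)$. Lemma~\ref{lem-round} gives clopen sets $\widetilde U_i\subset\pi^{-1}(s(T_i))$ which cover $\pi^{-1}(C)$, and whose translates by the $T_i$ lie over $V$ with multiplicity at most two. The sets
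\[
U_{i,j}=\{x\in X:\pi^{-1}(x)\subset\widetilde U_i\}
\]
are open and cover $C\cap X_j$. Their translates lie in $V$ with multiplicity at most two. The bisections $T_iU_{i,j}$, for all $i$ and $j$, are as required.
\end{proof}

\section{Regularity of algebras with tame isotropy}\label{sec-main}

We can now state our main theorem.

\begin{thm}\label{main}
Suppose that $G$ is amenable and recurrent and that $\dim X=N<\infty$. Let $A$ be fibered over $G$ with tame isotropy.
\begin{enumerate}
\item If $x,y\in\Cu(A)$ satisfy $(k+1)x\le ky$ for some $k$, and $y$ generates a dynamical ideal, then $x\le y$.
\item If $A$ is nuclear and all its ideals are dynamical, then $A$ is $\Zz$-stable and has nuclear dimension at most one.
\end{enumerate}
\end{thm}

The proof comes after Corollary~\ref{cor-error}. We start by showing that a tame algebra compares long direct sums almost exactly. This is why no uniform bound on the isotropy algebras is needed.

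\begin{lemma}\label{lem-sums}
Given $m\ge2$ and $0<\eta<1$, there is $k_0$ with the following property. Let $B$ be $m$-tame and $T$ a finite set. For $t\in T$, let $x_t,y_t\in\Cu(B)$ and integers $n_t\ge1$ satisfy $x_t\le n_t[1]$ and $\widehat x_t\le\widehat y_t$. If $n=\sum_tn_t\ge k_0\max_tn_t$, then
\[
\sum_tx_t\le\sum_ty_t+\lfloor2\eta n\rfloor[1].
\]
\end{lemma}

\begin{proof}
Write $x(T')$, $y(T')$ and $n(T')$ for sums over $T'\subset T$. We prove by induction on $l\ge0$ that, once $n/\max_tn_t$ is large enough, there are $T'\subset T$ and an integer $\kappa\in[\eta n,2\eta n-2]$ with
\[
n(T')\ge\min\Bigl(1,\frac{l\eta}{4m}\Bigr)n\qquad\text{and}\qquad x(T')\le y(T)+\kappa[1].
\]
For $l\ge4m/\eta$ this is the lemma. For $l=0$ take $T'=\emptyset$.

For the inductive step, split $T$ into $T_1,\dots,T_m$ with $n(T_j)\ge n/(2m)$. Apply the inductive hypothesis to each part to get $T_j'$ and $\kappa_j$. Choose $T''\subset T\setminus\bigcup_jT_j'$ with $n(T'')+m\le\eta n/(2m)$, such that either $n(T'')\ge\eta n/(4m)$ or $T''$ contains all remaining indices. Let $x_j'\ll x(T_j')$. By (C2) there are $c_j$ with
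\[
x_j'+c_j\le y(T_j)+\kappa_j[1]\le x(T_j')+c_j.
\]
If a functional has $\lambda([1])=1$, then $\lambda(x(T_j'))$ is finite and at most $\lambda(y(T_j))$. So $\lambda(c_j)\ge\kappa_j\ge\eta n/(2m)$. It follows that $\widehat{x(T'')}+m\widehat{[1]}\le\widehat c_j+\widehat{[1]}$ on all functionals. By tameness, $x(T'')\le\sum_j(c_j+[1])$. Taking suprema over the $x'_j$ gives
\[
x(T'')+\sum_jx(T_j')\le y(T)+\kappa[1],\qquad\kappa=\sum_j(\kappa_j+1).
\]
Finally, $\eta n\le\kappa\le2\eta n-m$.
\end{proof}

Next we transport comparisons from isotropy algebras to $A$. We need three observations about the algebras $A_Y$.

First, if compact neighborhoods $B_k$ decrease to $Y$ and $c\in M_n(A)$ is self-adjoint, then
\begin{equation}\label{eq-norm}
\|p_{B_k}cp_{B_k}\|\longrightarrow\|p_Ycp_Y\|.
\end{equation}
Indeed, a weak$^*$ limit of states supported under the $p_{B_k}$ is a state supported under $p_Y$.

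Second, if $Z$ is clopen in $Y$, then $A_Z\subset A_Y$. To see this, multiply on both sides by a function that is $1$ on $Z$ and $0$ on $Y\setminus Z$.

Third, suppose that $Y=g_1Z\sqcup\dots\sqcup g_nZ$, where $g_1=\mathrm{id}$ and $v_k$ implements $g_k$ on $Z$. The same cutting shows that $v_kp_Z\in A_Y$. So there is a unital homomorphism
\begin{equation}\label{eq-matrix}
M_n(A_Z)\to A_Y,\qquad(c_{kl})\mapsto\sum_{k,l}v_kc_{kl}v_l^*.
\end{equation}
It sends $(p_Zv_k^*cv_lp_Z)$ to $p_Ycp_Y$ whenever these entries lie in $A_Z$. For $Z=\{z\}$ it identifies $M_n(A_z)$ with $p_YAp_Y$.

\begin{lemma}\label{lem-spread}
There is a countable family $\mathcal C$ of compact subsets of $X$ with the following property. Let $z\in X$ and $\eps>0$, and let $c_1,c_2$ be self-adjoint matrices over $\Aa$ with $(p_zc_1p_z)_+\precsim(p_zc_2p_z)_+$ over $A_z$. Then $z$ lies in some $Z'\in\mathcal C$ such that, for every compact $Z\subset Z'$, the $p_Zc_ip_Z$ are matrices over $A_Z$ and
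\[
(p_Zc_1p_Z-\eps)_+\precsim(p_Zc_2p_Z)_+\quad\text{over }A_Z.
\]
We can take $Z'$ inside any given neighborhood of $z$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ consist of the sets of common fixed points, in some $B\in\Kk$, of finitely many members of $\Tt$ defined on $B$. Choose a matrix $\xi$ over $\Aa$ such that $p_z\xi p_z$ witnesses the given comparison to within less than $\eps$. Write the entries of $c_1$, $c_2$ and $\xi$ as sums of homogeneous elements, and discard the summands whose type does not fix $z$. Call the results $c_1'$, $c_2'$ and $\xi'$, and replace the $c_i'$ by their real parts.

Put $d=(c_1')_+-\xi'^*(c_2')_+\xi'$, so that $\|p_zdp_z\|<\eps$. Let $B\in\Kk$ be a small neighborhood of $z$. Then $p_Bap_B=0$ for every discarded summand $a$, and $\|p_Bdp_B\|<\eps$ by \eqref{eq-norm}. Let $Z'$ be the set of points of $B$ fixed by all the remaining types. For compact $Z\subset Z'$, the projection $p_Z$ commutes with $c_i'$ and $\xi'$. Also $p_Zc_ip_Z=c_i'p_Z$ and $\|dp_Z\|<\eps$. Now use (C1).
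\end{proof}

\begin{lemma}\label{lem-lift}
Let $Y\subset X$ be compact and let $c_1,c_2$ be self-adjoint matrices over $A$. Suppose that the $p_Yc_ip_Y$ are matrices over $A_Y$ and that $(p_Yc_1p_Y)_+\precsim(p_Yc_2p_Y)_+$ over $A_Y$. Then for each $\eps>0$ there is $\chi\in C_c(X,[0,1])$, equal to $1$ on $Y$, with $(\chi c_1\chi-\eps)_+\precsim(c_2)_+$ over $A$.
\end{lemma}

\begin{proof}
Choose matrices $c_i'=c_i'^*$ and $\xi$ over $A$ that commute with $p_Y$, such that $c_i'p_Y=p_Yc_ip_Y$ and $d=(c_1')_+-\xi^*(c_2')_+\xi$ satisfies $\|dp_Y\|<\eps$. Let $\chi_k\in C_c(X,[0,1])$ be $1$ on $Y$, with supports shrinking to $Y$. Their commutators with $c_i'$ and $\xi$ tend to zero weakly. After passing to convex combinations, they tend to zero in norm. By \eqref{eq-norm}, $\chi_k(c_i-c_i')\chi_k\to0$. Hence
\[
(\chi_kc_1\chi_k)_+-\xi^*(\chi_kc_2\chi_k)_+\xi-\chi_kd\chi_k\to0.
\]
For large $k$, $\|\chi_kd\chi_k\|$ is close to $\|dp_Y\|<\eps$, and (C1) applies.
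\end{proof}

For the rest of this section we assume the hypotheses of Theorem~\ref{main}. We will often replace $b\in A_+$ by $\tilde b-\delta$, where $\tilde b\in\Aa$ is self-adjoint and $\|b-\tilde b\|\le\delta$. This element of the unitization is controlled by a compact set, is close to $b$, and satisfies $\tilde b-\delta\le b$.

\begin{lemma}\label{lem-glimm}
Let $b\in A_+$ be full, $C\subset X$ compact and $n\ge1$. Then there is an open set $W$ with $C\subset G\cdot W$ and $n[W]\le[b]$.
\end{lemma}

\begin{proof}
We first show that if $A_x$ is $m$-tame, then $n[U]\le[b]$ for some open $U\ni x$. Let $e\in C_c(X)_+$ be $1$ near $x$. By fullness there are $\xi_1,\dots,\xi_L\in\Aa$, and $\tilde b$ and $\delta$ as above, with
\[
\Bigl\|e-\sum_i\xi_i^*(\tilde b-\delta)\xi_i\Bigr\|<\tfrac12.
\]
Let $K$ control $\tilde b$ and the $\xi_i$. By recurrence, the orbit of $x$ contains $mL(n+m)$ points $x_t$, one of them $x$, such that $e(x_t)=1$ and the sets $K^2\cdot x_t$ are disjoint. Put $F_t=K\cdot x_t$ and $F=\bigcup_tF_t$.

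By \eqref{eq-matrix}, $y_t=[(p_{F_t}(\tilde b-\delta)p_{F_t})_+]$ is an element of $\Cu(A_x)$. Compressing the displayed inequality by $p_{x_t}$ gives $[1]\le Ly_t$. Divide the $y_t$ into $m$ equal groups. By tameness,
\[
n[1]\le\sum_ty_t=[(p_F(\tilde b-\delta)p_F)_+].
\]
Let $g,g'\in C_c(X,[0,1])$ restrict on $F$ to $1_{\{x\}}$ and to $1$. Lemma~\ref{lem-lift}, for $g\otimes1_n$ and $g'(\tilde b-\delta)g'$, gives $n[U]\le[b]$ with $U=\{\chi^2g>1/2\}$.

The saturations of these sets $U$ cover $X$, by Definition~\ref{def-tame}(1). So there are open sets $U_1,\dots,U_k$ with thin boundaries, each with compact closure in such a $U$, and with $C\subset\bigcup_iG\cdot U_i$. Choose $e_i\in C_c(X)_+$ equal to $1$ on $U_i$, rows $\xi_i\in M_{1,n}(\Aa)$, and new $\tilde b$ and $\delta$, such that
\[
\|\xi_i^*(\tilde b-\delta)\xi_i-e_i\otimes1_n\|<\tfrac12.
\]
Let $K$ now control the entries of all $\xi_i^*(\tilde b-\delta)\xi_j$, and put
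\[
W_i=U_i\setminus K\cdot\bigcup_{j<i}\overline{U_j},\qquad W=\bigcup_iW_i.
\]
Take $g_i\in C_0(X)_+$ with $\{g_i>0\}=W_i$, and put $\xi=\sum_i\xi_ig_i$. The cross terms in $\xi^*(\tilde b-\delta)\xi$ vanish, so $\xi^*b\xi\ge\frac12\sum_ig_i^2\otimes1_n$. Thus $n[W]\le[b]$.

Finally, consider an orbit that meets $C$, and the least $i$ such that it meets $U_i$. It meets $U_i$ infinitely often. It meets $K\cdot\bigcup_{j<i}\overline{U_j}$ only finitely often, as the boundaries are thin. So it meets $W_i$.
\end{proof}

The next proposition is the core of the proof.

\begin{prop}\label{prop-error}
Let $a,b\in A_+$ satisfy $k[a]\le k[b]$ for some $k\ge1$, and let $\eps_0,\eta_0>0$. Then there are finitely many precompact open sets $R_i$ such that
\[
[(a-\eps_0)_+]\le[b]+\sum_i[R_i]\qquad\text{and}\qquad\sum_i\nu(R_i)\le\eta_0\ \text{ for all }\nu\in M(G).
\]
\end{prop}

\begin{proof}
Call $c\in C_c(X)_+$ an \emph{error} if there are $0<\eps<\eps_0$ and finitely many open sets $R_i$ with $\sum_i1_{R_i}\le c$ and $[(a-\eps)_+]\le[b]+\sum_i[R_i]$. We need an error which is small for all $\nu\in M(G)$.

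\emph{Step 1: one measure.} Fix $\nu\in M(G)$ and $0<\eta<1$. We find an error $c$ with $\nu(c)<7\eta$.

Put $\eps=\eps_0/7$. Choose $\xi\in M_k(\Aa)$, a self-adjoint $\tilde a\in\Aa$ with $\|a-\tilde a\|<\eps$, and $\tilde b$ and $\delta$, such that
\begin{equation}\label{eq-witness}
\bigl\|\tilde a\otimes1_k-\xi^*\bigl((\tilde b-\delta)\otimes1_k\bigr)\xi\bigr\|<\eps.
\end{equation}
Let $K$ control $\tilde a$, $\tilde b$ and the entries of $\xi$. Choose $m$ so that the invariant set $\Omega=\{x:A_x\text{ is $m$-tame}\}$ has outer measure greater than $\nu(X)-\eta$. Let $k_0$ be as in Lemma~\ref{lem-sums}.

By (G1) there is a Borel subrelation $\Rr_1$ of the orbit relation, with classes $[x]_1$ of size at most some $n_0$, such that the sets
\[
X'=\{x:K\cdot x\subset[x]_1\},\qquad X''=\{x:K^2\cdot x\subset[x]_1\}
\]
satisfy $\nu(X\setminus X'')<\eta$. Note that $K\cdot X''\subset X'$. By (G1) and (G2) we can choose a larger Borel subrelation $\Rr_2$, with finite classes $[x]_2$, such that
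\[
X^*=\{x\in X':|[x]_2\cap X'|\ge k_0n_0\}
\]
satisfies $\nu(X\setminus X^*)<2\eta$. Split a Borel transversal for $\Rr_2|_{X^*}$ into countably many Borel sets $T$ with two properties. For $z\in T$, the set $[z]_2\cap X'$ is enumerated as $g_1z,\dots,g_nz$ by fixed $g_l\in\Tt$ with $g_1=\mathrm{id}$. Also each $g_lT$ is contained in $X''$ or disjoint from it.

Let $z\in T\cap\Omega$ and $F=[z]_2\cap X'$. Let $F_t$ be the intersections of $F$ with the $\Rr_1$-classes that meet it, and write $F^\circ$ and $F_t^\circ$ for intersections with $X''$. Using \eqref{eq-matrix}, define elements of $\Cu(A_z)$ by
\[
x_t=[(p_{F_t^\circ}(\tilde a-\eps)p_{F_t^\circ})_+],\qquad y_t=[(p_{F_t}(\tilde b-\delta)p_{F_t})_+].
\]
Since $K\cdot F_t^\circ\subset F_t$, compressing \eqref{eq-witness} gives $kx_t\le ky_t$. Also $x_t\le|F_t|\,[1]$. The compressions of $\tilde a$ and $\tilde b$ to $F$ are block diagonal with respect to the $F_t$, because $F\subset X'$. So Lemma~\ref{lem-sums} gives
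\[
[(p_{F^\circ}(\tilde a-\eps)p_{F^\circ})_+]\le[(p_F(\tilde b-\delta)p_F)_+]+\lfloor2\eta n\rfloor[p_z].
\]

Let $v_l$ implement $g_l$ near $z$. The last inequality concerns matrices over $\Aa$ with entries $v_l^*(\tilde a-\eps)v_{l'}$, $v_l^*(\tilde b-\delta)v_{l'}$ and $v_1^*v_1$. Apply Lemma~\ref{lem-spread} to them, followed by \eqref{eq-matrix}. We get $Z'\in\mathcal C$ containing $z$ with the following property. If $Z\subset Z'\cap T$ is compact, $Y=\bigcup_lg_lZ$ and $Y^\circ=Y\cap X''$, then
\begin{equation}\label{eq-tower}
[(p_{Y^\circ}(\tilde a-2\eps)p_{Y^\circ})_+]\le[(p_Y(\tilde b-\delta)p_Y)_+]+\lfloor2\eta n\rfloor[p_Z]\quad\text{in }\Cu(A_Y),
\end{equation}
and both compressions lie in $A_Y$.

Only countably many sets $Z'\cap T$ occur. Their translates by the $g_l$ cover $\Omega\cap X^*$, and hence a Borel set of measure greater than $\nu(X)-3\eta$. So we can choose finitely many disjoint compact sets $Z_j$ as above, with heights $n_j$ and towers $Y_j$, such that $Y=\bigcup_jY_j$ has $\nu(X\setminus Y)<3\eta$. The set $Y^\circ=Y\cap X''$ is clopen in $Y$, and $\nu(X\setminus Y^\circ)<4\eta$. Moreover $(K\cdot Y_j)\cap Y_{j'}=\emptyset$ for $j\ne j'$. Therefore the inequalities \eqref{eq-tower} add up to the same inequality for $Y$, with last term $\sum_j\lfloor2\eta n_j\rfloor[p_{Z_j}]$.

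Choose $g,g',f_j\in C_c(X,[0,1])$ which restrict on $Y$ to $1_{Y^\circ}$, $1$ and $1_{Z_j}$. Since $\sum_jn_j\nu(Z_j)\le1$, we can arrange that $\sum_j\lfloor2\eta n_j\rfloor\,\nu(\{f_j>0\})<3\eta$. Let $f$ be the direct sum of $\lfloor2\eta n_j\rfloor$ copies of each $f_j$. Apply Lemma~\ref{lem-lift} to
\[
c_1=g(\tilde a-2\eps)g,\qquad c_2=g'(\tilde b-\delta)g'\oplus f,
\]
and put $h=\chi g$. Since $hah-4\eps\le\chi c_1\chi-\eps$, we get $(hah-4\eps)_+\precsim b\oplus f$.

Choose $e\in C_c(X,[0,1])$ with $\|a^{1/2}(1-e)a^{1/2}\|<\eps$. Then $a\le a^{1/2}h^2a^{1/2}+a^{1/2}e(1-h^2)a^{1/2}+\eps$, and (C1) gives
\[
(a-5\eps)_+\precsim b\oplus f\oplus e(1-h^2).
\]
The function $e(1-h^2)$ vanishes on $Y^\circ$. So the open supports of the functions on the right have total measure less than $7\eta$. As $[(a-6\eps)_+]\ll[(a-5\eps)_+]$, we can shrink each of them to an open set with compact closure inside it. A sum of Urysohn functions is then an error $c$ with $\nu(c)<7\eta$.

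\emph{Step 2: averaging.} Let $c$ and $c'$ be errors, with a common $\eps$. Let $f$ and $f'$ be direct sums of functions representing the corresponding open sets. Choose $e\in C_c(X)_+$ with $(a-\eps)_+\precsim e$, and $e'\in C_c(X)_+$ equal to $1$ on $\supp e$. Let $t$ be the coordinate function on $[-1,1]$. The function $t_++t_-+(\frac12-|t|)_+$ is invertible and $t_+t_-=0$. Hence, over $A\otimes C[-1,1]$,
\[
(a-\eps)_+\otimes1\precsim(b\otimes1)\oplus(f\otimes t_+)\oplus(f'\otimes t_-)\oplus\bigl(e\otimes(\tfrac12-|t|)_+\bigr).
\]

The sequence $(\psi_l)$ of Theorem~\ref{dynamics}(1) asymptotically commutes with homogeneous elements, and hence with $A$. So $d\otimes g\mapsto(d\,g(\psi_l))_l$ is a homomorphism $A\otimes C[-1,1]\to\ell^\infty(A)/c_0(A)$. Fix $\eps<\eps'<\eps_0$. For large $l$ it follows that
\[
(a-\eps')_+\precsim b\oplus f(\psi_l)_+\oplus f'(\psi_l)_-\oplus e\,(\tfrac12-|\psi_l|)_+.
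\]
Therefore
\[
c_l=c\,\min(1,1+\psi_l)+c'\min(1,1-\psi_l)+2e'(1-|\psi_l|)
\]
is an error. By Theorem~\ref{dynamics}(1), $\nu(c_l)\to\frac12(\nu(c)+\nu(c'))$ uniformly on $M(G)$.

Thus the functions $\nu\mapsto\nu(c)$, for errors $c$, have convex closure in $C(M(G))$. Suppose that each of them has maximum at least $\eta_0$. The Hahn--Banach theorem gives a probability measure on $M(G)$ against which each has integral at least $\eta_0$. Its barycenter contradicts Step~1.
\end{proof}

Both the hypotheses and the conclusions of Theorem~\ref{main} are unaffected by stabilization. From now on we replace $A$ by its stabilization and $G$ by $G\times(\NN\times\NN)$. Then every Cuntz class is represented in $A$, and finitely many precompact open sets can be shifted to be disjoint.

\begin{corollary}\label{cor-error}
If $x,y\in\Cu(A)$ satisfy $kx\le ky$ for some $k\ge1$, and $W$ is open with $G\cdot W=X$, then $x\le y+(2N+2)[W]$.
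\end{corollary}

\begin{proof}
Let $x'\ll x''\ll x$, and choose $y''\ll y$ with $kx''\le ky''$. Cutting down by an approximate unit from $C_c(X)$, we find a precompact open set $O$ and positive $a,b\in A|_O$ with $x'\ll[a]\le x''$ and $y''\le[b]\le y$. Then $k[a]\le k[b]$ over the hereditary subalgebra $A|_O$.

By compactness of $\overline O$, there is $L$ such that $\nu(O)\le L\nu(W)$ for all invariant Borel measures $\nu$. Apply Proposition~\ref{prop-error} to $A|_O$ with $\eta_0=1/(3L)$, and shift the sets $R_i$ to be disjoint. Their union $R$ satisfies $x'\le y+[R]$, and $3\nu(R)\le\nu(W)$ for every invariant Borel measure $\nu$. Apply Theorem~\ref{dynamics}(2) to compact subsets of $R$, with bisections small enough to be implemented. By \eqref{eq-mult}, $[R]\le(2N+2)[W]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For (1), we pass to the ideal generated by $y$, and so assume that $y$ is full. Let $x'\ll x$. Then $x'\le[O]$ for a precompact open set $O$. Lemma~\ref{lem-glimm} gives an open set $W$ with $\overline O\subset G\cdot W$ and $(k+1)(2N+2)[W]\le y$. Choose open sets $W''\subset W'\subset W$, each with compact closure in the next, such that still $\overline O\subset G\cdot W''$. Let $w''\ll w'\ll w$ be $2N+2$ times their classes.

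Since $w'+kw\le y$, (C2) gives $y_1$ with $w''+y_1\le y\le w'+y_1$ and $kw'\le y_1$. Then
\[
(k+1)x'\le ky\le kw'+ky_1\le(k+1)y_1.
\]
The class $x'$ belongs to the ideal $I=A|_{G\cdot W''}$. Write $y_1=[b]$, let $e$ be strictly positive in $I$, and put $y_2=[ebe]\le y_1$. Witnesses for the displayed inequality can be taken over $I$, and then approximately over $eI$. So $(k+1)x'\le(k+1)y_2$ in $\Cu(I)$. Corollary~\ref{cor-error}, applied to $I$, gives $x'\le y_2+w''\le y$. This proves (1).

For (2), $\Cu(A)$ is almost unperforated by (1). By Theorem~\ref{thm-quoted} it remains to prove divisibility. We do so by realizing ranks; for simple algebras compare \cite{Thi}. We claim that for $x'\ll x$ and $0<\alpha<\alpha'$ there is $y$ with
\begin{equation}\label{eq-rank}
\alpha\widehat{x'}\le\widehat y\le\alpha'\widehat x .
\end{equation}
We may assume that $x=[a]$ is full. Choose $\eps>0$ with $x'\le[(a-3\eps)_+]$. Let $a_1=g(a)$, where $0\le g\le1$ vanishes on $[0,2\eps]$ and is $1$ on $[3\eps,\infty)$. Then $d_\tau(x')\le\tau(a_1)\le d_\tau(x)$ for every lower semicontinuous trace $\tau$.

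Choose a precompact open set $O$ with $[(a-\eps)_+]\le[O]$, and an integer $l\ge1/(\alpha'-\alpha)$. Lemma~\ref{lem-glimm} gives $W=\{e>0\}$, with $e\in C_0(X)_+$, such that $O\subset G\cdot W$ and $l[W]\le x$. Then $(a-\eps)_+$ lies in the ideal generated by $e$. Hence $a_1$ is a finite sum $\sum_i\xi_i^*e\xi_i$. Put
\[
h=\sum_ie^{1/2}\xi_i\xi_i^*e^{1/2},\qquad y=\sum_{j\ge0}[(\alpha h-j)_+].
\]
Both sums are finite, $\tau(h)=\tau(a_1)$, and $d_\tau(h)\le d_\tau(x)/l$. For $t>0$, the number of integers $j\ge0$ with $\alpha t>j$ lies between $\alpha t$ and $\alpha t+1$. So
\[
\alpha\tau(h)\le d_\tau(y)\le\alpha\tau(h)+d_\tau(h),
\]
and \eqref{eq-rank} follows from (C4).

Now let $x$ be the supremum of $x_1\ll x_2\ll\cdots$, let $n\ge1$, and let $\alpha_j>0$ increase strictly to $\alpha=2/(2n+1)$. Choose $y_j$ with $\alpha_{2j}\widehat x_j\le\widehat y_j\le\alpha_{2j+1}\widehat x_{j+1}$. By (C3) the $y_j$ increase, and their supremum $y$ has $\widehat y=\alpha\widehat x$. Since $n\alpha<1<(n+1)\alpha$, (C3) gives $ny\le x\le(n+1)y$.
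\end{proof}

\section{Applications to twists, Cartan subalgebras and crossed products}\label{sec-app}

Throughout this section $X$ has finite covering dimension. For a twist $E$ over $G$, let $X_E$ be the set of $x\in X$ for which $\Cst(E|_x;G|_x)$ has finite nuclear dimension. It contains every point with locally finite isotropy group, where this algebra is AF. It also contains every point with virtually polycyclic isotropy group, by the theorem of Eckhardt and Wu that twisted $\Cst$-algebras of such groups have finite nuclear dimension \cite{EW}.

By Example~\ref{ex-twist} and Lemma~\ref{lem-tame}, every quotient of $\Cst(E;G)$ has tame isotropy algebras at the points of $X_E$. So Theorem~\ref{main} contains part (3) of the theorem in the introduction. The next two corollaries contain parts (1) and (2).

\begin{corollary}\label{cor-simple}
Suppose that $\Cst_{\mathrm r}(E;G)$ is simple and non-elementary, and that $X_E$ is non-empty and conull for every invariant Radon measure. Then $\Cst_{\mathrm r}(E;G)$ is classifiable if and only if $G$ is amenable.
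\end{corollary}

\begin{proof}
The algebra is nuclear if and only if $G$ is amenable \cite{Tak}, and it then satisfies the UCT \cite{BaLi}. So assume that $G$ is amenable. Simplicity makes $G$ minimal. If some orbit is locally closed, then $X$ is a single discrete orbit. The algebra is then Morita equivalent to $\Cst(E|_x;G|_x)$, and has finite nuclear dimension.

Otherwise $G$ is recurrent. By minimality, $X$ is the only non-empty locally closed invariant set, and every finite invariant measure on an open set extends to an invariant Radon measure on $X$. So the isotropy is tame, and Theorem~\ref{main}(2) applies.
\end{proof}

\begin{corollary}\label{cor-quotient}
If $G$ is amenable and $X_E=X$, then every simple quotient $A$ of $\Cst(E;G)$ has nuclear dimension at most one.
\end{corollary}

\begin{proof}
The kernel of $C_0(X)\to A$ is $C_0(X\setminus F)$ for a closed invariant set $F$. Then $A$ is a quotient of $\Cst(E|_F;G|_F)$, and $G|_F$ is minimal. If $G|_F$ is recurrent, apply Theorem~\ref{main}(2). Otherwise $A$ is Morita equivalent to some $A_x$. Its nuclear dimension is then finite, and so at most one by \cite{CETWW,CE}.
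\end{proof}

Recall that $G$ is \emph{strongly effective} if, for every closed invariant set $F$, the interior of the isotropy of $G|_F$ is $F$.

\begin{corollary}\label{cor-effective}
Suppose that $G$ is amenable and strongly effective and that $X_E=X$. The following are equivalent, and they imply that $\Cst(E;G)$ has nuclear dimension at most one:
\begin{enumerate}
\item no orbit of $G$ is locally closed;
\item $\Cst(E;G)$ is $\Zz$-stable;
\item $\Cst(E;G)$ has no non-zero elementary subquotient.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply the uniqueness theorem for twists over effective groupoids \cite{Arm} to the amenable groupoids $G|_F$. It shows that all ideals are dynamical, so (1) implies (2) by Theorem~\ref{main}. Since $\Zz$-stability passes to subquotients, (2) implies (3). A locally closed orbit is discrete and open in its closure. By strong effectiveness its isotropy is trivial, so it gives an elementary subquotient. Thus (3) implies (1).
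\end{proof}

When there are no traces, the hypothesis on the isotropy disappears.

\begin{corollary}
Let $A$ be a unital, simple, separable and nuclear $\Cst$-algebra without tracial states. If $A$ has a Cartan subalgebra with finite-dimensional spectrum, then $A$ is purely infinite. In particular, R{\o}rdam's nuclear algebra with a finite and an infinite projection \cite{Ror1} has no such Cartan subalgebra.
\end{corollary}

\begin{proof}
By \cite{Ren}, $A=\Cst_{\mathrm r}(E;G)$, where $G$ has a point with trivial isotropy. The groupoid $G$ is minimal and amenable. It has no invariant probability measure, since one would give a tracial state. In particular $X$ is not finite, so $G$ is recurrent. Hence $A$ is $\Zz$-stable by Theorem~\ref{main}, and purely infinite by \cite{Ror2}.
\end{proof}

We finish with two examples.

\begin{example}
Let $\Gamma$ be a countable group whose amenable subgroups are virtually polycyclic, such as a hyperbolic group or a subgroup of $\mathrm{GL}_n(\ZZ)$. The stabilizers of an amenable action are amenable. So for every amenable action of $\Gamma$ on a finite-dimensional compact metrizable space, and every twist, all simple quotients of the twisted crossed product have nuclear dimension at most one.

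Next let $\Gamma=F\wr\Lambda$, where $F$ is finite and $\Lambda$ is any countably infinite amenable group. Consider a minimal, topologically free action of $\Gamma$ on such a space, and suppose that it factors onto a free action of $\Lambda$. Its stabilizers are locally finite. So all its twisted crossed products are classifiable, whether or not the action is essentially free.
\end{example}

\begin{example}
Let a countably infinite amenable group $\Gamma$ act on a unital, separable, nuclear $\Cst$-algebra $D$, with $D\rtimes\Gamma$ simple. Suppose that the center of $D$ contains an invariant unital copy of $C(X)$, where $X$ is finite-dimensional and the action on $X$ is free. Then $D\rtimes\Gamma$ is fibered over $\Gamma\ltimes X$, and its isotropy algebras are quotients of the fibers of $D$ over $X$. Hence $D\rtimes\Gamma$ is $\Zz$-stable as soon as, for each invariant measure, almost every fiber has finite nuclear dimension or finite radius of comparison.
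\end{example}

\begin{thebibliography}{99}

\bibitem{ADR} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable groupoids}, Monogr. Enseign. Math. 36, Geneva, 2000.

\bibitem{APT} R. Antoine, F. Perera and H. Thiel, \emph{Tensor products and regularity properties of Cuntz semigroups}, Mem. Amer. Math. Soc. 251 (2018).

\bibitem{Arm} B. Armstrong, \emph{A uniqueness theorem for twisted groupoid $\Cst$-algebras}, J. Funct. Anal. 283 (2022).

\bibitem{BaLi} S. Barlak and X. Li, \emph{Cartan subalgebras and the UCT problem}, Adv. Math. 316 (2017).

\bibitem{BF} J. Beck and T. Fiala, \emph{``Integer-making'' theorems}, Discrete Appl. Math. 3 (1981).

\bibitem{BRTTW} B. Blackadar, L. Robert, A. Tikuisis, A. Toms and W. Winter, \emph{An algebraic approach to the radius of comparison}, Trans. Amer. Math. Soc. 364 (2012).

\bibitem{BoLi} C. B\"onicke and K. Li, \emph{Nuclear dimension of subhomogeneous twisted groupoid $\Cst$-algebras and dynamic asymptotic dimension}, arXiv:2309.17178.

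\bibitem{CE} J. Castillejos and S. Evington, \emph{Nuclear dimension of simple stably projectionless $\Cst$-algebras}, Anal. PDE 13 (2020).

\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and W. Winter, \emph{Nuclear dimension of simple $\Cst$-algebras}, Invent. Math. 224 (2021).

\bibitem{CFW} A. Connes, J. Feldman and B. Weiss, \emph{An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem{CDGHV} K. Courtney, A. Duwenig, M. C. Georgescu, A. an Huef and M. G. Viola, \emph{Alexandrov groupoids and the nuclear dimension of twisted groupoid $\Cst$-algebras}, J. Funct. Anal. 286 (2024).

\bibitem{EW} C. Eckhardt and J. Wu, \emph{Nuclear dimension and virtually polycyclic groups}, arXiv preprint, 2024.

\bibitem{ERS} G. A. Elliott, L. Robert and L. Santiago, \emph{The cone of lower semicontinuous traces on a $\Cst$-algebra}, Amer. J. Math. 133 (2011).

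\bibitem{Eng} R. Engelking, \emph{Dimension theory}, North-Holland, 1978.

\bibitem{EHSSTW} S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis and S. White, \emph{Regular simple nuclear $\Cst$-algebras}, arXiv:2610.09390.

\bibitem{EP} R. Exel and D. Pitts, \emph{Characterizing groupoid $\Cst$-algebras of non-Hausdorff \'etale groupoids}, Lecture Notes in Math. 2306, Springer, 2022.

\bibitem{GK} J. Giol and D. Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. 639 (2010).

\bibitem{GL} E. Glasner and C. Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

\bibitem{GWY} E. Guentner, R. Willett and G. Yu, \emph{Dynamic asymptotic dimension: relation to dynamics, topology, coarse geometry, and $\Cst$-algebras}, Math. Ann. 367 (2017).

\bibitem{HW} I. Hirshberg and J. Wu, \emph{Long thin covers and nuclear dimension}, arXiv preprint, 2023.

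\bibitem{aHW} A. an Huef and D. P. Williams, \emph{Nuclear dimension of groupoid $\Cst$-algebras with large abelian isotropy, with applications to $\Cst$-algebras of directed graphs and twists}, arXiv:2412.10241.

\bibitem{Jos} M. Joseph, \emph{Amenable wreath products with non almost finite actions of mean dimension zero}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem{KS} D. Kerr and G. Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm. Math. Phys. 374 (2020).

\bibitem{KLTV} G. Kopsacheilis, H.-C. Liao, A. Tikuisis and A. Vaccaro, \emph{Uniform property $\Gamma$ and the small boundary property}, arXiv preprint, 2024.

\bibitem{Li} X. Li, \emph{Every classifiable simple $\Cst$-algebra has a Cartan subalgebra}, Invent. Math. 219 (2020).

\bibitem{Lin} E. Lindenstrauss, \emph{Lowering topological entropy}, J. Anal. Math. 67 (1995).

\bibitem{LMW} C. Liu, X. Ma and J. Wu, \emph{Groupoid strict comparison for ample groupoids: fiberwise supramenability and topological amenability}, arXiv:2610.08511.

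\bibitem{LM} S. Lovett and R. Meka, \emph{Constructive discrepancy minimization by walking on the edges}, SIAM J. Comput. 44 (2015).

\bibitem{OA1} OpenAI, \emph{Cuntz comparison and Jiang--Su absorption}, preprint, 2026, github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{Nuclear dimension and Jiang--Su stability without elementary subquotients}, preprint, 2026, github.com/openai/math.

\bibitem{Ren} J. Renault, \emph{Cartan subalgebras in $\Cst$-algebras}, Irish Math. Soc. Bull. 61 (2008).

\bibitem{Rob1} L. Robert, \emph{Nuclear dimension and $n$-comparison}, M\"unster J. Math. 4 (2011).

\bibitem{Rob2} L. Robert, \emph{The cone of functionals on the Cuntz semigroup}, Math. Scand. 113 (2013).

\bibitem{Ror1} M. R{\o}rdam, \emph{A simple $\Cst$-algebra with a finite and an infinite projection}, Acta Math. 191 (2003).

\bibitem{Ror2} M. R{\o}rdam, \emph{The stable and the real rank of $\Zz$-absorbing $\Cst$-algebras}, Internat. J. Math. 15 (2004).

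\bibitem{Tak} T. Takeishi, \emph{On nuclearity of $\Cst$-algebras of Fell bundles over \'etale groupoids}, Publ. Res. Inst. Math. Sci. 50 (2014).

\bibitem{Thi} H. Thiel, \emph{Ranks of operators and pureness of $\Cst$-algebras}, arXiv:2610.06761.

\bibitem{WZ} W. Winter and J. Zacharias, \emph{The nuclear dimension of $\Cst$-algebras}, Adv. Math. 224 (2010).

\end{thebibliography}

\end{document}
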